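\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\R{\mathbb{R}}
\newcommand\Hq{\mathbb{H}}
\newcommand\FF{\mathbb{F}}
\newcommand\pp{\mathfrak{p}}
\newcommand{\inner}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}

\title{The Filling Theorem in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

How small can the volume of a manifold be, once the distances between
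its boundary points are bounded below? Following Gromov \cite{Gr}, a
compact Riemannian manifold is a {\em minimal filling} if no manifold
with the same boundary, and with boundary distances at least as large,
has smaller volume. Regions in Euclidean space and in negatively curved
symmetric spaces are minimal fillings \cite{Gr,BCG}. Here we prove the
same for a large class of symmetric spaces of higher rank, which includes
$\SL_k(\R)/\SO(k)$ and the Siegel spaces of every rank.

Everything rests on one extension property. A $1$-Lipschitz map from a
compact subset of a Riemannian manifold into one of these spaces $X$ has
an extension whose differential has singular values summing to at most
$\dim X$. Such an extension cannot increase volume.

Call $X$ {\em admissible} if it is a Riemannian product of factors of the
following kinds:
\begin{enumerate}
\item[(a)] the line $\R$;
\item[(b)] a complete, simply connected surface of nonpositive (possibly
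variable) curvature;
\item[(c)] the symmetric space, with any invariant metric, of a complex
simple Lie group or of one of the groups
\begin{gather*}
\SL_k(\R),\quad \SL_k(\Hq),\quad \Sp_{2k}(\R),\quad \SO^*(2k),\quad \SO(p,q),\\
\SU(p,p),\quad \Sp(p,p),\quad E_{6(6)},\quad E_{7(7)}.
\end{gather*}
\end{enumerate}

\begin{theorem}[The Filling Theorem]
\label{thm:filling}
Let $X$ be admissible of dimension $n\geq 2$, and let $D\subset X$ be a
compact connected region with smooth boundary. Let $N$ be a compact
connected Riemannian $n$-manifold with $\partial N=\partial D$ such that
$d_N(p,q)\geq d_X(p,q)$ for all $p,q\in\partial D$. Then
$$\Vol(N)\geq \Vol(D).$$
Equality holds if and only if there is an isometry $N\to D$ which is the
identity on the boundary.
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item Nothing is assumed about the topology, orientability or curvature
of $N$. The region $D$ need not be small or convex.

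\item The theorem does not cover every symmetric space. The irreducible
spaces of higher rank that remain open are those of $\SU(p,q)$ and
$\Sp(p,q)$ with $2\leq p<q$, and those of nine exceptional real groups.
The obstacle is described in \S\ref{sec:caution}.

\item For $n=2$ the theorem says that every region in a simply connected
complete surface of nonpositive curvature is the unique minimal filling
among surfaces of {\em all} topological types.
\end{enumerate}

Burago and Ivanov have conjectured that every simple Riemannian manifold
is a minimal filling; see \cite{BI1,Iv2}, and \cite{Cr} for background.
They proved this for metrics close to a Euclidean or real hyperbolic
metric \cite{BI1,BI2}, and Ruan \cite{Ru} treated metrics close to the
other rank one symmetric metrics. Ivanov \cite{Iv1} proved it in
dimension two when the competing surface is a disc. In higher rank,
sharp volume inequalities are known for products of rank one spaces
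\cite{CF2,Me}. To our knowledge Theorem \ref{thm:filling} is the first
proof of minimality, for arbitrarily large regions, in an irreducible
space of higher rank. The related question of boundary rigidity, where
the boundary distances are assumed to be {\em equal}, was settled for
strictly convex regions in these spaces in \cite{SUV}.

Our method is the higher rank barycenter method of Connell and Farb
\cite{CF1}, which builds on \cite{BCG}. They express the differential of
a barycenter map through two matrix integrals over a boundary of $X$, and
cancel the small eigenvalues of one against those of the other. This
bounds the Jacobian by a constant that does not depend on the measure.
For minimal fillings the constant must be exactly $1$, and we modify the
barycenter so that the cancellation loses nothing.

\bigskip
\noindent{\bf Marked length spectra.}
The construction is equivariant, so it also applies to closed manifolds.
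Write $\ell_N(\gamma)$ for the least length of a loop in $N$ that is
freely homotopic to $\gamma$.

\begin{theorem}[Lengths and volumes]
\label{thm:lengths}
Let $X$ be an admissible symmetric space of noncompact type, and let
$M=\Gamma\backslash X$ be a closed $n$-manifold with $\Gamma<\Isom(X)^0$.
Let $N$ be a closed, connected, oriented Riemannian $n$-manifold, and let
$f:N\to M$ be a continuous map with
$\ell_M(f\circ\gamma)\leq\ell_N(\gamma)$ for every loop $\gamma$. Then
$$|\deg f|\,\Vol(M)\leq \Vol(N).$$
Equality holds if and only if $f$ is homotopic to a Riemannian covering.
\end{theorem}

Taking $f$ to be the identity gives the following.

\begin{corollary}
\label{cor:lengths}
Let $(M,g_0)$ be as in Theorem \ref{thm:lengths}, and let $g$ be any
Riemannian metric on $M$ with $\ell_g\geq\ell_{g_0}$. Then
$\Vol(M,g)\geq\Vol(M,g_0)$, with equality only if $g$ is isometric to
$g_0$.
\end{corollary}

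In rank one this inequality follows from \cite{BCG}. For pairs of
negatively curved metrics on a surface it is due to Croke and Dairbekov
\cite{CD}. In higher rank, \cite{CF1} gives it up to a multiplicative
constant, apart from the factors excluded there. For irreducible $X$ the
corollary would follow from the minimal entropy conjecture, which we do
not prove.

\bigskip
\noindent{\bf Outline of the proof of Theorem \ref{thm:filling}.}
We extend the identity map of $\partial D$ to a map $F:N\to X$, one
factor of $X$ at a time. The main case is a factor of type (c).

\bigskip
\noindent{\bf Step 1 (Constructing the map):}
Busemann functions extend from $\partial D$ to $1$-Lipschitz functions on
$N$, and exponentiating them attaches to each $y\in N$ a measure on a
boundary of $X$. We use a minimal flag manifold $G/P$ in place of the
Furstenberg boundary, and an exponent larger than the conformal one.
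Through a representation of $G$, the measure becomes a positive definite
matrix (\S\ref{sec:measures}). The point $F(y)$ is the barycenter of this
matrix (\S\ref{sec:barycenter}). For real hyperbolic space this amounts
to the projection used in \cite{BI2}, and the idea of raising the
exponent comes from there.

\bigskip
\noindent{\bf Step 2 (The Jacobian estimate):}
Differentiation gives $dF=A^{-1}T$. The two factors are computed from the
same matrix, and its eigenvalues drop out of the estimates for both
(\S\ref{sec:jacobian}). The resulting bound is sharp when the
representation is {\em balanced}. Balanced representations are found in
\S\ref{sec:balancing}.

\bigskip
\noindent{\bf Step 3 (Finishing the proof):}
The image of $F$ contains $D$ for topological reasons, and
$|\Jac F|\leq1$. For closed manifolds we must also make the extended
Busemann functions equivariant (\S\ref{sec:finish}).

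\section{Patterson-Sullivan measures and representations}
\label{sec:measures}

In this section and the next, $X=G/K$ is an irreducible symmetric space
of noncompact type and of dimension $n$, with $G$ connected and of finite
center. Standard facts about $X$ can be found in \cite{Eb}.

\subsection{Basic properties}

Let $o$ be the point fixed by $K$, let $\mathfrak g=\mathfrak k\oplus\pp$
be the Cartan decomposition, and identify $\pp$ with $T_oX$. For
$\theta\in\partial X$ let $B_\theta$ be the Busemann function which
vanishes at $o$ and decreases toward $\theta$. It is $1$-Lipschitz, and
\begin{equation}
\label{eq:cocycle}
B_\theta(gx)=B_{g^{-1}\theta}(x)+B_\theta(go).
\end{equation}

Let $V$ be a nontrivial real representation of $G$, of finite dimension
$m$. Fix an inner product on $V$ for which $K$ acts by orthogonal
matrices and $\pp$ by symmetric ones. We use the same letter for an
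element of $G$ or $\mathfrak g$ and for its matrix. Since $K$ acts
irreducibly on $\pp$, there is $c>0$ with
$$\tr(vw)=c\inner{v,w}\qquad (v,w\in\pp).$$
Let $a$ be the maximum of the operator norm $\|v\|$ over unit vectors
$v\in\pp$. Then
\begin{equation}
\label{eq:positive}
|\tr(vT)|\leq a\,|v|\,\tr T\qquad
\text{for all $v\in\pp$ and all positive semidefinite $T$.}
\end{equation}

Choose a unit vector $u\in\pp$ which has $a$ as an eigenvalue. Let $P$ be
the stabilizer of the point $u(\infty)\in\partial X$, let
$S=G\cdot u(\infty)\cong G/P$, and let $\nu$ be the $K$-invariant
probability measure on $S$. For $\theta\in S$ let $u_\theta\in\pp$ be the
unit vector pointing to $\theta$. Let $E_\theta$ be the $a$-eigenspace of
$u_\theta$, and $\Pi_\theta$ the orthogonal projection onto $E_\theta$.
If $z\in E_\theta$ is a unit vector, the functional
$v\mapsto\inner{vz,z}$ on $\pp$ has norm at most $a$ and takes the value
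$a$ at $u_\theta$. Hence
\begin{equation}
\label{eq:moment}
\inner{vz,z}=a\inner{v,u_\theta}|z|^2\qquad(v\in\pp,\ z\in E_\theta).
\end{equation}

\subsection{Balanced representations}

We call $V$ {\em balanced} if $u$ can be chosen so that $P$ is a maximal
parabolic subgroup and
$$\int_S\Pi_\theta\,d\nu(\theta)=bI\qquad\text{for some }b>0.$$

\begin{theorem}[The Balancing Theorem]
\label{thm:balancing}
Every irreducible factor of a space of type (c) can be written as $G/K$
for a group $G$ that has a balanced representation.
\end{theorem}

The proof is given in \S\ref{sec:balancing} and uses nothing from the
intervening sections. From now on $V$ is balanced.

\begin{lemma}
\label{lem:conformal}
There is $h>0$ such that for all $g\in G$ and $\theta\in S$,
$$g^{-1}\Pi_\theta\, (g^{-1})^{T}=e^{2aB_\theta(go)}\,\Pi_{g^{-1}\theta}
\qquad\text{and}\qquad
\frac{d(g_*\nu)}{d\nu}(\theta)=e^{-hB_\theta(go)}.$$
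\end{lemma}

\begin{proof}
After conjugating by $K$ we may take $\theta=u(\infty)$. Let
$\mathfrak n$ be the sum of the eigenspaces of $\ad u$ with positive
eigenvalue. Write $g=\exp(Y)\exp(w)k$ with $Y\in\mathfrak n$, $k\in K$,
and $w\in\pp$ commuting with $u$. Then $B_\theta(go)=-\inner{w,u}$ and
$g^{-1}\theta=k^{-1}\theta$.

The algebra $\mathfrak n$ raises eigenvalues of $u$, so $Y$ annihilates
$E_\theta$. The symmetric matrix $w$ preserves $E_\theta$, and by
\eqref{eq:moment} it acts there as the scalar $a\inner{w,u}$. Thus
$g^{-1}$ agrees on $E_\theta$ with $e^{aB_\theta(go)}k^{-1}$. This gives
the first formula.

The derivative in the second formula is the Jacobian of $g^{-1}$ at
$\theta$, which is $\exp\tr(\ad w|_{\mathfrak n})$. The functional
$w\mapsto\tr(\ad w|_{\mathfrak n})$ is the restriction of a character of
the centralizer of $u$. As $P$ is maximal, the center of this centralizer
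meets $\pp$ in $\R u$. So the functional equals $h\inner{w,u}$, where
$h=\tr(\ad u|_{\mathfrak n})>0$.
\end{proof}

The measures $g_*\nu$ therefore form a conformal density on $G/P$. They
play the role that Albuquerque's Patterson-Sullivan measures \cite{Al}
play in \cite{CF1}.

\subsection{The matrix of a function}

Let $\mathcal B(S)$ be the space of bounded Borel functions on $S$. The
group $G$ acts on it by
$$(g\phi)(\theta)=\phi(g^{-1}\theta)+B_\theta(go).$$
This action preserves distances in the supremum norm. By
\eqref{eq:cocycle}, the map sending $x\in X$ to the function
$B(x):\theta\mapsto B_\theta(x)$ is equivariant. Put $\kappa=h+2a$ and
define
$$\Sigma(\phi)=\int_S e^{-\kappa\phi(\theta)}\,\Pi_\theta\,d\nu(\theta).$$
This matrix is positive definite, being at least
$be^{-\kappa\sup\phi}I$.

\begin{proposition}
\label{prop:matrix}
For $g\in G$ and $\phi\in\mathcal B(S)$ we have
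$\Sigma(g\phi)=g\Sigma(\phi)g^T$ and $\Sigma(B(go))=b\,gg^T$. Moreover
\begin{equation}
\label{eq:constants}
\kappa\, a\, m=2\,c\,n .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:conformal} and the choice of $\kappa$,
$$g^{-1}\Sigma(g\phi)(g^{-1})^T
=\int_S e^{-\kappa\phi(g^{-1}\theta)}\,\Pi_{g^{-1}\theta}\,d(g_*\nu)(\theta)
=\Sigma(\phi).$$
The case $\phi=0$ is the second assertion. Differentiate that assertion
along $g=\exp(tv)$, for $v\in\pp$, to get
\begin{equation}
\label{eq:derivative}
\kappa\int_S\inner{v,u_\theta}\Pi_\theta\,d\nu(\theta)=2bv .
\end{equation}
By \eqref{eq:moment},
$\tr(v\Pi_\theta)=a\inner{v,u_\theta}\tr\Pi_\theta$, and
$\tr\Pi_\theta=bm$. Multiply \eqref{eq:derivative} by $v$, take traces,
and sum over an orthonormal basis of $\pp$. The result is
$\kappa abm=2bcn$.
\end{proof}

\section{The barycenter of a positive matrix}
\label{sec:barycenter}

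Give the space of positive definite matrices on $V$ its usual
$\mathrm{GL}(V)$-invariant metric, in which
$d(I,\Sigma)^2=\tr\big((\log\Sigma)^2\big)$. It is complete, simply
connected and nonpositively curved. The map $go\mapsto gg^T$ identifies
$X$ with the complete totally geodesic submanifold $\exp\pp$.

We define the {\em barycenter} $\bary(\Sigma)\in X$ to be the nearest
point of this submanifold to $\Sigma$. Equivalently, it is the point $go$
that minimizes the strictly convex function
$$go\longmapsto
\tr\Big(\big(\log (g^{-1}\Sigma\, (g^{-1})^T)\big)^2\Big).$$
Nearest point projection onto a complete totally geodesic submanifold is
smooth; in this setting that is Mostow's decomposition \cite{Mo}. Clearly
$\bary(g\Sigma g^T)=g\bary(\Sigma)$. The geodesic leaving $I$ toward
$\Sigma$ has direction $\log\Sigma$, so
\begin{equation}
\label{eq:critical}
\bary(\Sigma)=o\quad\Longleftrightarrow\quad
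\tr(v\log\Sigma)=0\ \text{ for all }v\in\pp .
\end{equation}
Elements of $\pp$ have trace zero, so $\bary(bI)=o$. With Proposition
\ref{prop:matrix} this proves the following.

\begin{proposition}
\label{prop:retraction}
The map $\Psi=\bary\circ\,\Sigma:\mathcal B(S)\to X$ is $G$-equivariant,
and $\Psi(B(x))=x$ for all $x\in X$.
\end{proposition}

\section{The Jacobian estimate}
\label{sec:jacobian}

For a linear map $T$ between Euclidean spaces, let $\|T\|_1$ be the sum
of its singular values. This is a norm. It satisfies
$\|AT\|_1\leq\|A\|\,\|T\|_1$, and $\|w\otimes\omega\|_1=|w|\,|\omega|$ for
a vector $w$ and a covector $\omega$. If both spaces have dimension $n$,
the arithmetic-geometric mean inequality gives
\begin{equation}
\label{eq:amgm}
\|T\|_1\leq n\ \Longrightarrow\ |\det T|\leq1,
\text{ with equality only if $T$ is an isometry.}
\end{equation}

In this section $N$ is any connected Riemannian manifold, possibly with
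boundary. A family $\phi_y\in\mathcal B(S)$, $y\in N$, is {\em short} if
$y\mapsto\phi_y(\theta)$ is $1$-Lipschitz for every $\theta$.

\begin{theorem}[The Jacobian Estimate]
\label{thm:jacobian}
Let $X$ and $\Psi$ be as in Proposition \ref{prop:retraction}, and let
$\phi_y$ be a short family. Then $F(y)=\Psi(\phi_y)$ is locally Lipschitz,
and $\|dF\|_1\leq n$ almost everywhere.
\end{theorem}

\subsection{Finding the differential}

The map $y\mapsto\Sigma(\phi_y)$ is locally Lipschitz and $\bary$ is
smooth, so $F$ is locally Lipschitz. By the theorems of Rademacher and
Fubini, almost every $y$ has the following property: for $\nu$-almost
every $\theta$, the function $y'\mapsto\phi_{y'}(\theta)$ has a
differential $\omega_\theta$ at $y$, and $|\omega_\theta|\leq1$. Fix such
a point $y$.

Translating the family by an element of $G$ keeps it short, so we may
assume $F(y)=o$. Write $d\mu=e^{-\kappa\phi_y}d\nu$ and
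$\Sigma=\Sigma(\phi_y)=\int\Pi_\theta\,d\mu$. By dominated convergence,
$y'\mapsto\Sigma(\phi_{y'})$ is differentiable at $y$, and its derivative
in a direction $\xi$ is
$$\dot\Sigma=-\kappa\int_S\omega_\theta(\xi)\,\Pi_\theta\,d\mu(\theta).$$

Let $L$ be the differential of the matrix logarithm at $\Sigma$. It is
given by the classical formula
\begin{equation}
\label{eq:log}
L(Z)=\int_0^\infty(\Sigma+t)^{-1}Z\,(\Sigma+t)^{-1}\,dt .
\end{equation}
In an orthonormal eigenbasis of $\Sigma$, with eigenvalues $\sigma_i$,
this reads
$$L(Z)_{ij}=\frac{\log\sigma_i-\log\sigma_j}{\sigma_i-\sigma_j}\,Z_{ij},$$
where the quotient means $1/\sigma_i$ if $\sigma_i=\sigma_j$.

Write $F(y')=\exp(w(y'))\,o$ with $w(y')\in\pp$. By \eqref{eq:critical},
$$\tr\Big(v\log\big(e^{-w(y')}\,\Sigma(\phi_{y'})\,e^{-w(y')}\big)\Big)=0
\qquad\text{for all }v\in\pp.$$
Differentiating at $y$, with $\dot w=dF(\xi)$, gives
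$\tr\big(vL(\dot w\Sigma+\Sigma\dot w)\big)=\tr\big(vL(\dot\Sigma)\big)$.
Define an endomorphism $A$ of $\pp$ and vectors $W_\theta\in\pp$ by
$$\inner{Aw,v}=\tr\big(vL(w\Sigma+\Sigma w)\big),\qquad
\inner{W_\theta,v}=\tr\big(vL(\Pi_\theta)\big).$$
We have shown that
\begin{equation}
\label{eq:differential}
A\circ dF=-\kappa\int_S W_\theta\otimes\omega_\theta\,d\mu(\theta).
\end{equation}

\subsection{Cancelling the eigenvalues}

The measure $\mu$ is not under our control, and the $\sigma_i$ may be
arbitrarily small or far apart. Neither side of \eqref{eq:differential}
suffers from this.

\begin{lemma}[The denominator]
\label{lem:denominator}
The map $A$ is invertible, and $\|A^{-1}\|\leq 1/(2c)$.
\end{lemma}

\begin{proof}
In an eigenbasis of $\Sigma$,
$$\inner{Av,v}=\sum_{i,j}v_{ij}^2\,(\sigma_i+\sigma_j)\,
\frac{\log\sigma_i-\log\sigma_j}{\sigma_i-\sigma_j}.$$
With $\delta=\frac12\log(\sigma_i/\sigma_j)$, the coefficient of
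$v_{ij}^2$ is $2\delta\coth\delta\geq2$. Hence
$\inner{Av,v}\geq2\tr(v^2)=2c|v|^2$.
\end{proof}

\begin{lemma}[The numerator]
\label{lem:numerator}
We have $\int_S|W_\theta|\,d\mu(\theta)\leq am$.
\end{lemma}

\begin{proof}
By \eqref{eq:log} the matrix $L(\Pi_\theta)$ is positive semidefinite. So
\eqref{eq:positive} gives $|W_\theta|\leq a\tr L(\Pi_\theta)$. Since $L$
is linear and $L(\Sigma)=I$,
$$\int_S\tr L(\Pi_\theta)\,d\mu(\theta)=\tr L(\Sigma)=m.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jacobian}]
Combining \eqref{eq:differential}, the two lemmas and
\eqref{eq:constants},
$$\|dF\|_1\leq\kappa\,\|A^{-1}\|\int_S|W_\theta|\,|\omega_\theta|\,d\mu(\theta)
\leq\frac{\kappa am}{2c}=n.\qedhere$$
\end{proof}

\subsection{Products and surfaces}

We can now prove the extension property stated in the introduction.

\begin{theorem}[The Extension Theorem]
\label{thm:extension}
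Let $X$ be admissible, let $Z\subset N$ be compact and nonempty, and let
$f:Z\to X$ satisfy $d_X(f(p),f(q))\leq d_N(p,q)$. Then $f$ extends to a
Lipschitz map $F:N\to X$ with $\|dF\|_1\leq\dim X$ almost everywhere.
\end{theorem}

The components of $f$ are $1$-Lipschitz, and
$\|(dF_1,\dots,dF_l)\|_1\leq\sum\|dF_i\|_1$. So it is enough to treat one
irreducible factor. For $X=\R$ take
$F(y)=\min_{p\in Z}\big(f(p)+d_N(p,y)\big)$. For a factor of type (c)
take the short family
$$\phi_y(\theta)=\min_{p\in Z}\big(B_\theta(f(p))+d_N(p,y)\big).$$
If $y\in Z$ then $\phi_y=B(f(y))$. Thus $F(y)=\Psi(\phi_y)$ extends $f$
by Proposition \ref{prop:retraction}, and Theorem \ref{thm:jacobian}
applies.

It remains to treat a surface $X$ of type (b). Here half-planes replace
horoballs, and the barycenter is a curved version of the Steiner point of
a convex set. For a unit vector $e\in T_xX$, let $b_e$ be the signed
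distance from the geodesic through $x$ orthogonal to $e$, positive on the
side to which $e$ points. The function $b_e(z)$ is smooth in $(e,z)$ and
$1$-Lipschitz in $z$.

\begin{lemma}
\label{lem:nested}
Let $\gamma$ be a unit speed geodesic in $X$, let $e(t)$ be a parallel
unit field along $\gamma$, and let $\alpha=\inner{e,\dot\gamma}$. Then
$$\alpha\,\big(b_{e(t)}(z)-b_{e(0)}(z)\big)\leq-\alpha^2t
\qquad\text{for all $z\in X$ and $t\geq0$.}$$
\end{lemma}

\begin{proof}
The geodesics $s\mapsto\exp_{\gamma(t)}(s\,e(t)^\perp)$ form a variation.
The normal component $J(s)$ of its variation field satisfies the Jacobi
equation with $J(0)=\alpha$. Also $J'(0)=0$, because $e^\perp$ is
parallel. As the curvature is nonpositive, $\alpha J(s)\geq\alpha^2$ for
all $s$. By the first variation formula,
$\partial_tb_{e(t)}(z)=-J(s)$, where $s$ is the parameter of the foot of
the perpendicular from $z$.
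\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension} for surfaces]
Fix a probability measure $\lambda$ with support $Z$. For $\epsilon>0$
put
$$\phi^\epsilon_e(y)=-\epsilon\log\int_Z
e^{-(b_e(f(p))+d_N(p,y))/\epsilon}\,d\lambda(p).$$
As $\epsilon\to0$ this converges, locally boundedly, to
$\phi^0_e(y)=\min_{p\in Z}\big(b_e(f(p))+d_N(p,y)\big)$. For
$\epsilon\geq0$ the function $\phi^\epsilon_e$ is $1$-Lipschitz. Define a
continuous vector field on $X$ by integrating over the unit circle of
$T_xX$:
$$\Theta^\epsilon_y(x)=\frac1\pi\int\phi^\epsilon_e(y)\,e\;de .$$

The assignment $b_e\mapsto\phi^\epsilon_e(y)$ preserves order and
commutes with adding constants. So Lemma \ref{lem:nested} remains true
with $\phi^\epsilon_e(y)$ in place of $b_e(z)$. Integrating over $e$ and
using $\frac1\pi\int\alpha^2\,de=1$, we obtain
$$\inner{\Theta^\epsilon_y(\gamma(t)),\dot\gamma(t)}\leq
\inner{\Theta^\epsilon_y(\gamma(0)),\dot\gamma(0)}-t\qquad(t\geq0).$$
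Hence $\Theta^\epsilon_y$ points inward along large circles, and so has a
zero $F^\epsilon(y)$. The same inequality shows that
\begin{equation}
\label{eq:zero}
d_X(x,F^\epsilon(y))\leq|\Theta^\epsilon_y(x)|\qquad\text{for all }x\in X.
\end{equation}
In particular the zero is unique. Taking $x=F^\epsilon(y)$ in
\eqref{eq:zero}, applied at $y'$, gives
$$d_X(F^\epsilon(y),F^\epsilon(y'))\leq
|\Theta^\epsilon_{y'}(x)-\Theta^\epsilon_y(x)|\leq2\,d_N(y,y').$$

Let $\epsilon>0$. For almost every $y$, the map $F^\epsilon$ is
differentiable at $y$, and so is $d_N(p,\cdot)$ for $\lambda$-almost
every $p$. At such a point {\em every} $\phi^\epsilon_e$ is
differentiable. The last display then gives
$|dF^\epsilon(\xi)|\leq|T\xi|$ for all $\xi$, where
$T=\frac1\pi\int e\otimes d\phi^\epsilon_e\,de$. Therefore
$\|dF^\epsilon\|_1\leq\|T\|_1\leq2$.

By \eqref{eq:zero} with $x=F^0(y)$, the maps $F^\epsilon$ converge to
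$F^0$ pointwise. They are uniformly Lipschitz, so in local coordinates
they converge uniformly and their differentials converge weak-$*$. The
bound $\|dF^\epsilon\|_1\leq2$ is a convex condition, and so passes to
$F^0$. Finally, if $y\in Z$ then $\phi^0_e(y)=b_e(f(y))$, which vanishes
for every $e$ based at $f(y)$. Thus $F^0(y)=f(y)$.
\end{proof}

\subsection{A cautionary example}
\label{sec:caution}

The Balancing Theorem is what makes the estimate sharp. Let $G=\SU(p,q)$
or $\Sp(p,q)$ with $p<q$, acting on $V=\FF^p\oplus\FF^q$. The spaces
$E_\theta$ are the isotropic $\FF$-lines, and
$\Sigma_0=\int\Pi_\theta\,d\nu$ equals $1/(2p)$ on the first summand and
$1/(2q)$ on the second.

Since $\log\Sigma_0$ commutes with $K$, it is orthogonal to $\pp$, so
Proposition \ref{prop:retraction} still holds. Lemmas
\ref{lem:denominator} and \ref{lem:numerator} are also unaffected. But
the right side of \eqref{eq:derivative} becomes $(\frac1{2p}+\frac1{2q})v$,
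and then
$$\frac{\kappa am}{2c}=\frac{(p+q)^2}{4pq}\,n>n.$$
For these spaces the argument yields only
$\Vol(N)\geq\big(4pq/(p+q)^2\big)^n\Vol(D)$.

\section{Proof of the Balancing Theorem}
\label{sec:balancing}

Let $\mathfrak a\subset\pp$ be a maximal abelian subspace. Every element
of $\pp$ is $K$-conjugate into $\mathfrak a$. So $a$ is the length of a
longest restricted weight $\chi$ of $V$, and we may take $u=\chi/|\chi|$.
The parabolic $P$ is maximal exactly when $\chi$ is proportional to a
fundamental weight of the restricted root system.

We may disregard $\SO(1,1)$, whose symmetric space is a line. We may also
disregard $\SO(2,2)$ and $\SO^*(4)$, whose symmetric spaces are products
of copies of that of $\SL_2(\R)$. The restricted root systems used below
are tabulated in \cite[Appendix C]{Kn}. Write
$\Sigma_0=\int\Pi_\theta\,d\nu$. This symmetric matrix commutes with $K$.

\subsection{Representations irreducible under $K$}

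Suppose that $V$ is a vector space over $\FF=\R$, $\mathbb C$ or $\Hq$,
that $G$ acts $\FF$-linearly, and that $K$ acts irreducibly over $\FF$.
The eigenspaces of $\Sigma_0$ are $K$-invariant $\FF$-subspaces, so
$\Sigma_0$ is scalar. This covers the following cases.
$$\begin{array}{l|l|l|l}
G&V&\mathfrak k&\chi\\ \hline
\SL_k(\R)&\R^k&\mathfrak{so}(k)&\varepsilon_1\text{ in }A_{k-1}\\
\SL_k(\Hq)&\Hq^k&\mathfrak{sp}(k)&\varepsilon_1\text{ in }A_{k-1}\\
\Sp_{2k}(\R)&\R^{2k}&\mathfrak u(k)&\varepsilon_1\text{ in }C_k\\
\SO^*(2k),\ k\geq3&\Hq^k&\mathfrak u(k)&
\varepsilon_1\text{ in }C_{\lfloor k/2\rfloor}\text{ or }BC_{\lfloor k/2\rfloor}\\
E_{6(6)}&\R^{27}&\mathfrak{sp}(4)&\text{minuscule}\\
E_{7(7)}&\R^{56}&\mathfrak{su}(8)&\text{minuscule}\\
\text{complex simple}&\text{fundamental}&\text{compact form}&\text{the highest weight}
\end{array}$$
In every row $\chi$ is fundamental. Irreducibility under $K$ is clear in
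the first four rows. In the last row it holds because $V$ is holomorphic
and irreducible, with $G$ taken simply connected.

For the two exceptional real groups we use the standard branching rules
\cite{Sl}. The $27$-dimensional representation of $E_6$ stays irreducible
under $\mathfrak{sp}(4)$. The $56$-dimensional representation of $E_7$
restricts to $\mathfrak{su}(8)$ as the sum of $\Lambda^2\mathbb C^8$ and
its conjugate, so its real form is irreducible.

\subsection{Forms of split signature}

Let $G$ be $\SU(p,p)$, $\Sp(p,p)$, or $\SO(p,p)^0$ with $p\geq3$, and let
$V=\FF^p\oplus\FF^p$. Then $\chi=\varepsilon_1$ is fundamental in $C_p$
or $D_p$, and each $E_\theta$ is an isotropic $\FF$-line.

The two summands are irreducible and inequivalent under $K$, so
$\Sigma_0$ is a scalar on each. An isotropic vector has components of
equal length in the two summands, so the two blocks of $\Sigma_0$ have
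equal traces. They also have equal dimensions. Hence $\Sigma_0$ is
scalar.

\subsection{The remaining orthogonal groups}

Let $1\leq p<q$. Let $V$ be the real Clifford algebra with anticommuting
generators $e_1,\dots,e_p,f_1,\dots,f_q$, where $e_i^2=1$ and $f_j^2=-1$.
Make the monomials orthonormal, and let $G=\mathrm{Spin}(p,q)^0$ act by
left multiplication. The $e_i$ act by symmetric matrices and the $f_j$ by
skew ones. The space $\pp$ is spanned by the symmetric matrices $e_if_j$,
and $\mathfrak a$ by the commuting involutions $e_1f_1,\dots,e_pf_p$.

The generator $e_i$ anticommutes with $e_if_i$ and commutes with the
other involutions. So every pattern of signs occurs, and the weights are
$(\pm1,\dots,\pm1)$. We take $\chi=(1,\dots,1)$, which is proportional to
a fundamental weight of $B_p$. Then
$$\Pi_{u(\infty)}=2^{-p}\prod_{i=1}^p(1+e_if_i).$$
Each nonconstant term of the product has the form $\prod_{i\in I}e_if_i$
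for a nonempty set $I\subset\{1,\dots,p\}$. Pick $i\in I$. Since $q>p$,
the element $f_if_q=\exp(\frac\pi2f_if_q)$ of $K$ anticommutes with this
term. The average of the term under conjugation by $K$ is therefore zero,
and $\Sigma_0=2^{-p}I$.

This exhausts the list (c) and proves Theorem \ref{thm:balancing}. \qed

\section{Finishing the proof of the Filling Theorem}
\label{sec:finish}

For the cases of equality we use the following form of Reshetnyak's
theorem.

\begin{theorem}[see \cite{KMS}]
\label{thm:reshetnyak}
Let $F$ be a Lipschitz map between oriented Riemannian $n$-manifolds. If
$dF$ is an orientation preserving isometry almost everywhere, then $F$ is
a smooth local isometry.
\end{theorem}

\subsection{Regions with boundary}

\begin{proof}[Proof of Theorem \ref{thm:filling}]
Apply Theorem \ref{thm:extension} to the inclusion
$\partial N=\partial D\to X$. By \eqref{eq:amgm}, the extension $F$ has
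$|\Jac F|\leq1$ almost everywhere. Since $X$ is contractible and
$n\geq2$, the boundary map
$H_n(X,\partial D;\mathbb Z/2)\to H_{n-1}(\partial D;\mathbb Z/2)$ is an
isomorphism. Hence $F_*[N]=[D]$, and $F(N)\supset D$. The area formula
gives
$$\Vol(D)\leq\int_X\#F^{-1}(x)\,dx=\int_N|\Jac F|\leq\Vol(N).$$

Suppose that equality holds. By \eqref{eq:amgm}, $dF$ is an isometry
almost everywhere, so $F$ is $1$-Lipschitz. Also $\#F^{-1}$ equals the
indicator function of $D$ almost everywhere. Thus
$\Vol(F^{-1}(U))=\Vol(U\cap D)$ for every open $U\subset X$, and in
particular $F(N)\subset D$.

We now argue as in \cite{BCG,BI1}. If two interior points of $N$ had the
same image, then for small $r$ two disjoint balls of radius $r$ would map
into one ball of radius $r$. This contradicts the last volume identity.
So $F$ is injective on the interior of $N$. By invariance of domain it
maps the interior homeomorphically onto an open subset of $D$, and this
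subset must be the whole interior of $D$. The Jacobian of a homeomorphism
has locally constant sign with respect to local orientations. By Theorem
\ref{thm:reshetnyak}, $F$ is an isometry between the interiors, and hence
between their completions $N$ and $D$. The converse is clear.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{thm:lengths}]
We may assume $\deg f\neq0$. Then $\rho=f_*:\pi_1(N)\to\Gamma$ has image
of finite index. Let $Y$ be the universal cover of $N$, with basepoint
$y_0$, and write $|\gamma|=d_Y(y_0,\gamma y_0)$.

Fix an irreducible factor $X_i=G/K$ of $X$ and a balanced representation
$V$ of $G$; a hyperbolic plane factor is treated with $G=\SL_2(\R)$. For
$\gamma\in\pi_1(N)$ let $g_\gamma\in G$ be any lift of the isometry by
which $\rho(\gamma)$ acts on $X_i$. The center of $G$ acts trivially on
$X_i$ and on $\mathcal B(S)$, so these two actions do not depend on the
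lift.

We claim that there is a constant $C$ with
\begin{equation}
\label{eq:growth}
B_\theta(g_\gamma o)\geq-|\gamma|-C\qquad
\text{for all }\gamma\in\pi_1(N),\ \theta\in S.
\end{equation}
We use the familiar device of recovering norms from finitely many traces;
compare \cite{AMS}. Below, $C'$ denotes constants independent of $\gamma$.

Let $\mathcal A\subset\operatorname{End}(V)$ be the linear span of all
the lifts $g_\gamma$. By the Borel density theorem \cite[Chapter V]{Ra},
$\mathcal A$ is also the span of $G$. So it is closed under transposition,
and the form $\tr(TT')$ is nondegenerate on it. Choose lifts
$g_{\gamma_1},\dots,g_{\gamma_r}$ that span $\mathcal A$. Then
$$\|T\|\leq C'\max_j|\tr(g_{\gamma_j}T)|\qquad\text{for all }T\in\mathcal A.$$

The Cartan decomposition gives $\|g\|\leq e^{a\,d(o,go)}$ for $g\in G$.
Applying this to all conjugates of $g$ gives
$|\tr g|\leq m\,e^{a\ell(g)}$, where $\ell(g)$ is the translation length
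of $g$ on $X_i$. By the hypothesis on lengths,
$$\ell(g_{\gamma_j}g_\gamma)\leq\ell_M(\rho(\gamma_j\gamma))
\leq\ell_N(\gamma_j\gamma)\leq|\gamma_j|+|\gamma|.$$
Therefore $\|g_\gamma\|\leq C'e^{a|\gamma|}$. For a unit vector
$z\in E_\theta$, the proof of Lemma \ref{lem:conformal} shows that
$e^{aB_\theta(g_\gamma o)}=|g_\gamma^{-1}z|\geq\|g_\gamma\|^{-1}$. This
proves \eqref{eq:growth}.

Now define, for $y\in Y$,
$$\phi_y(\theta)=\inf_{\gamma\in\pi_1(N)}
\big(B_\theta(g_\gamma o)+d_Y(y,\gamma y_0)\big).$$
By \eqref{eq:growth} this Borel function lies between $-C-d_Y(y,y_0)$ and
$d_Y(y,y_0)$. The family is short, and \eqref{eq:cocycle} gives
$\phi_{\gamma y}=g_\gamma\phi_y$. By Proposition \ref{prop:retraction}
and Theorem \ref{thm:jacobian}, the map $F_i(y)=\Psi(\phi_y)$ from $Y$ to
$X_i$ is $\rho$-equivariant and satisfies $\|dF_i\|_1\leq\dim X_i$.

Together the maps $F_i$ descend to a Lipschitz map $F:N\to M$ with
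$\|dF\|_1\leq n$. The geodesic homotopy in $X$ shows that $F$ is
homotopic to $f$. By \eqref{eq:amgm},
$$|\deg f|\,\Vol(M)=\Big|\int_N\Jac F\Big|\leq\Vol(N).$$
If equality holds, then $\Jac F$ is almost everywhere equal to $1$, or
almost everywhere equal to $-1$. By \eqref{eq:amgm} and Theorem
\ref{thm:reshetnyak}, $F$ is a local isometry, and hence a Riemannian
covering. Conversely, a Riemannian covering gives equality.
\end{proof}

\begin{thebibliography}{KMS}

\bibitem[AMS]{AMS} H. Abels, G. Margulis and G. Soifer, Semigroups
containing proximal linear maps, {\em Israel J. Math.} 91 (1995).

\bibitem[Al]{Al} P. Albuquerque, Patterson-Sullivan theory in higher rank
symmetric spaces, {\em Geom. Funct. Anal.} 9 (1999).

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et
rigidit\'es des espaces localement sym\'etriques de courbure strictement
n\'egative, {\em Geom. Funct. Anal.} 5 (1995).

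\bibitem[BI1]{BI1} D. Burago and S. Ivanov, Boundary rigidity and filling
volume minimality of metrics close to a flat one, {\em Ann. of Math.} 171
(2010).

\bibitem[BI2]{BI2} D. Burago and S. Ivanov, Area minimizers and boundary
rigidity of almost hyperbolic metrics, {\em Duke Math. J.} 162 (2013).

\bibitem[CF1]{CF1} C. Connell and B. Farb, The degree theorem in higher
rank, {\em J. Differential Geom.} 65 (2003); erratum, 105 (2017).

\bibitem[CF2]{CF2} C. Connell and B. Farb, Minimal entropy rigidity for
lattices in products of rank one symmetric spaces, {\em Comm. Anal.
Geom.} 11 (2003).

\bibitem[Cr]{Cr} C. Croke, Rigidity theorems in Riemannian geometry, in
{\em Geometric methods in inverse problems and PDE control}, Springer,
2004.

\bibitem[CD]{CD} C. Croke and N. Dairbekov, Lengths and volumes in
Riemannian manifolds, {\em Duke Math. J.} 125 (2004).

\bibitem[Eb]{Eb} P. Eberlein, {\em Geometry of nonpositively curved
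manifolds}, University of Chicago Press, 1996.

\bibitem[Gr]{Gr} M. Gromov, Filling Riemannian manifolds, {\em J.
Differential Geom.} 18 (1983).

\bibitem[Iv1]{Iv1} S. Ivanov, On two-dimensional minimal fillings,
{\em St. Petersburg Math. J.} 13 (2002).

\bibitem[Iv2]{Iv2} S. Ivanov, Volume comparison via boundary distances,
{\em Proceedings of the ICM}, Hyderabad, 2010.

\bibitem[Kn]{Kn} A. Knapp, {\em Lie groups beyond an introduction},
second edition, Birkh\"auser, 2002.

\bibitem[KMS]{KMS} R. Kupferman, C. Maor and A. Shachar, Reshetnyak
rigidity for Riemannian manifolds, {\em Arch. Ration. Mech. Anal.} 231
(2019).

\bibitem[Me]{Me} L. Merlin, Minimal entropy for uniform lattices in
product of hyperbolic planes, {\em Comment. Math. Helv.} 91 (2016).

\bibitem[Mo]{Mo} G. D. Mostow, Some new decomposition theorems for
semi-simple groups, {\em Mem. Amer. Math. Soc.} 14 (1955).

\bibitem[Ra]{Ra} M. S. Raghunathan, {\em Discrete subgroups of Lie
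groups}, Springer, 1972.

\bibitem[Ru]{Ru} Y. Ruan, Filling volume minimality and boundary rigidity
of metrics close to a negatively curved symmetric metric, arXiv preprint,
2022.

\bibitem[Sl]{Sl} R. Slansky, Group theory for unified model building,
{\em Phys. Rep.} 79 (1981).

\bibitem[SUV]{SUV} P. Stefanov, G. Uhlmann and A. Vasy, Local and global
boundary rigidity and the geodesic X-ray transform in the normal gauge,
{\em Ann. of Math.} 194 (2021).

\end{thebibliography}

\end{document}
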